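\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\mathsf{Re}\,}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}\newcommand{\Lc}{\mathcal L}\newcommand{\Hc}{\mathcal H}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\innp}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\divg}{\operatorname{div}}
\newcommand{\Ran}{\mathsf{Ran}}
\newcommand{\uin}{u_{\mathrm{in}}}
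\newcommand{\s}{\sigma}\newcommand{\f}{\varphi}\newcommand{\e}{\varepsilon}
\newcommand{\kk}{\kappa}\newcommand{\om}{\omega}
\newcommand{\stepp}{\smallskip\noindent$\bullet$\quad}

\begin{document}

\title[The Kolmogorov flow in the whole space]{Nonlinear stability and diffusion phenomenon for the Kolmogorov flow in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kolmogorov flow on $\R^2$ or $\R^3$ is nonlinearly stable under small localized perturbations if and only if its Reynolds number is at most $\sqrt2$. The perturbations are not periodic, so there is no spectral gap and the decay is dictated by the first Bloch waves. In the plane and below the threshold, we also show that a perturbation of small amplitude and arbitrary finite energy follows, for all times, a homogenized Navier--Stokes equation with an anisotropic eddy viscosity and a modified nonlinearity.
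\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper deals with a viscous incompressible fluid which fills $\R^d$, $d\in\{2,3\}$, and is driven by a sinusoidal force. The laminar response to this force is the Kolmogorov flow. The problem is to find the Reynolds numbers for which this flow is stable when the fluid is not confined to a periodic box. On the basis of linear computations, the physics literature gives the critical value $\sqrt2$. We prove that this is the exact threshold for the nonlinear equation, and that the critical flow itself is stable. The mechanism is diffusive: at large scales the periodic background acts on a perturbation as an additional viscosity, which is negative in some directions.

\subsection{The Kolmogorov flow in the whole space}

We choose units in which the viscosity and the wave number of the force are equal to 1. The velocity $V$ then satisfies
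\[
\partial_tV+V\cdot\nabla V+\nabla p=\Delta V+R\sin(x_2)e_1,\qquad \divg V=0\qquad\text{on }\R_+\times\R^d,
\]
where $R>0$ is the Reynolds number. The Kolmogorov flow is the stationary solution
\[
U(x)=R\sin(x_2)e_1 .
\]
Let $\Hc$ be the space of divergence free fields in $L^2(\R^d)$ and let $\PP$ be the orthogonal projection on $\Hc$. The perturbation $u=V-U$ solves
\begin{equation}\label{NS}
\partial_tu=\Lc u-\PP\divg(u\otimes u),\qquad u|_{t=0}=\uin,
\end{equation}
where
\[
\Lc u=\Delta u-\PP\divg(U\otimes u+u\otimes U).
\]
We write $\nr\cdot_p$ for the norm of $L^p(\R^d)$ and we set $\jap t=1+t$. The initial data are real and belong to
\[
X=\Hc\cap H^{d-2}(\R^d).
\]
We also use $\nr\cdot_X$ for the $H^{d-2}$ norm of fields and matrices which are not divergence free.

The energy identity for \eqref{NS} is
\begin{equation}\label{energy}
\frac12\frac d{dt}\nr u_2^2+\nr{\nabla u}_2^2=-R\int_{\R^d}\cos(x_2)u_1u_2\,dx .
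\end{equation}
Since $U$ does not decay and there is no Poincar\'e inequality, the right-hand side is not controlled by the dissipation, however small $R$ is. In fact, a slowly varying perturbation $v$ is quickly turned into $W(x_2)v$, where
\begin{equation}\label{def-W}
W(y)\xi=\xi-R\cos(y)\,\xi_2\,e_1 ,
\end{equation}
and this field generally has more energy than $v$.

\subsection{The critical Reynolds number}

The stability of $U$ was proposed as a model problem by Kolmogorov in his seminar of 1958--59 \cite{AM60}. Meshalkin and Sinai \cite{MS61} studied the linearized equation by continued fractions, for planar perturbations which are $2\pi$-periodic in $x_2$. In this class the first unstable modes are long waves, and they appear at $R=\sqrt2$ (see also \cite{Yud65,Gre74}).

Most of the later theory concerns tori. If the period in $x_1$ is not larger than the period $2\pi$ in $x_2$, the planar flow is globally stable for every $R$ \cite{Yud65,Mar86}. For the behavior at large Reynolds numbers on such short tori we refer to \cite{WZZ20,CJWZ25}. The long wave instability has recently been established for general periodic shear flows in \cite{CDMV25}, and studied in the presence of rotation in \cite{CDWW26}. The nonlinear results closest to ours concern the strip $\R\times(\R/2\pi\Z)$. They are due to Schneider \cite{Sch99}, who justified a Cahn--Hilliard equation near the threshold, and to Afendikov and Mielke \cite{AM05}.

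In the whole space, one has to consider all the Floquet exponents in the variable $x_2$, and not only the exponent 0. The corresponding spectral problems have been studied numerically \cite{Bea81,GYM83}. The long wave regime has been described by formal multiscale expansions \cite{Nep76,Siv85,DF91,GVF94}, in which the notion of eddy viscosity appears. We are not aware of a proof of linear stability for all Floquet exponents up to $R=\sqrt2$, nor of a nonlinear stability theorem in $\R^2$ or $\R^3$ for any $R>0$.

\subsection{Stability and instability in the whole space}

Our first two results determine the threshold.

\begin{theorem}[Stability up to the threshold]\label{th-stab}
Let $d\in\{2,3\}$ and $0<R\leq\sqrt2$. Set
\begin{equation}\label{def-a}
a=\frac d4\quad\text{if }R<\sqrt2,\qquad a=\frac d4-\frac18\quad\text{if }R=\sqrt2 .
\end{equation}
There exist $\e>0$ and $C>0$ such that, if $\uin\in X$ and $\nr\uin_1+\nr\uin_X\leq\e$, then the solution of \eqref{NS} is global and for all $t\geq0$
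\[
\nr{u(t)}_X\leq C\jap t^{-a}\big(\nr\uin_1+\nr\uin_X\big).
\]
\end{theorem}

Below the threshold, this is the rate given by the heat equation. At the threshold the eddy viscosity vanishes in the direction $e_1$, where only a dissipation of order four remains. This accounts for the loss of $\frac18$.

\begin{theorem}[Instability beyond the threshold]\label{th-instab}
Let $d\in\{2,3\}$ and $R>\sqrt2$. There exist $\e_*>0$, a real divergence free Schwartz field $u_*$, and sequences $\delta_j\to0$ and $T_j>0$ such that the solution of \eqref{NS} with $\uin=\delta_ju_*$ is defined on $[0,T_j]$ and satisfies $\nr{u(T_j)}_2\geq\e_*$.
\end{theorem}

The linear instability behind Theorem \ref{th-instab} is the one found in \cite{MS61}, and the passage to the nonlinear equation follows a known scheme \cite{GS95,FPS06}. We give the proof in order to have instability for the data allowed in Theorem \ref{th-stab}.

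\subsection{Comparison with the solution of a homogenized equation}

Now let $d=2$ and $R<\sqrt2$. In this case we can describe the perturbation, and its energy need not be small. We set
\begin{equation}\label{def-mu}
\mu(\xi)=\abs\xi^2-\frac{R^2}2\xi_1^2+4R^2\frac{\xi_1^2\xi_2^2}{\abs\xi^2},
\qquad
Q(v)=v\otimes v-\frac{R^2}2v_2^2\;e_1\otimes e_1 .
\end{equation}
The ratio $\mu(\xi)/\abs\xi^2$ is the eddy viscosity of \cite{Siv85,DF91}. It is positive in all directions exactly when $R<\sqrt2$. The homogenized equation is
\begin{equation}\label{hom}
\partial_tv+\mu(D)v+\PP\divg Q(v)=0,\qquad v|_{t=0}=\uin .
\end{equation}
Equations of this kind are derived formally in \cite{Siv85,GVF94}. Unlike \eqref{NS}, this one dissipates the energy. Indeed, for a divergence free field we have
\begin{equation}\label{cancel}
\int_{\R^2}Q(v):\nabla v=-\frac{R^2}2\int_{\R^2}v_2^2\,\partial_1v_1=\frac{R^2}2\int_{\R^2}v_2^2\,\partial_2v_2=0 .
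\end{equation}
Thus the usual theory of the planar Navier--Stokes equation applies to \eqref{hom}. For $\uin\in\Hc$ there is a unique solution $v\in C(\R_+;\Hc)$ with $\nabla v\in L^2(\R_+\times\R^2)$, and by the Ladyzhenskaya inequality
\begin{equation}\label{v-L4}
\nr v_{L^4(\R_+\times\R^2)}\leq C\nr\uin_2 .
\end{equation}

\begin{theorem}[Comparison with the homogenized equation]\label{th-hom}
Let $d=2$ and $0<R<\sqrt2$. For all $M>0$ and $\e>0$ there exists $\delta>0$ with the following property. If $\uin\in\Hc$ satisfies $\nr\uin_2\leq M$ and $\nr\uin_4\leq\delta$, then the solutions $u$ of \eqref{NS} and $v$ of \eqref{hom} satisfy
\[
\nr{u-W(x_2)v}_{L^4(\R_+\times\R^2)}\leq\e,\qquad \sup_{t\geq0}\nr{u(t)}_4\leq\e .
\]
Moreover $\nr{u(t)}_2\to0$ as $t\to+\infty$ and, for some $C$ which only depends on $R$,
\[
\sup_{t\geq0}\nr{u(t)}_2\leq C\big(\nr\uin_2+\nr\uin_2^2\big)+\e .
\]
\end{theorem}

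The typical example is $\uin(x)=\eta v_0(\eta x)$, with $v_0\in\Hc\cap L^4$ arbitrary and $\eta\to0$. The norm of $v$ in $L^4(\R_+\times\R^2)$ does not depend on $\eta$, and the two terms $\mu(D)v$ and $\divg Q(v)$ have the same size. The theorem therefore justifies the nonlinear equation \eqref{hom}, globally in time and for large data.

It also gives asymptotic stability in $\Hc$, without any localization. Indeed, by \eqref{energy} there is a time $t_1\in[0,1]$ at which $\nr{u(t_1)}_2+\nr{u(t_1)}_4\leq C\nr\uin_2$, and we can start from $t_1$. On the other hand, we make no claim about perturbations of large amplitude.

The strategy is borrowed from the work of Joly and Royer \cite{JR18} on the periodic damped wave equation. They decompose a non-selfadjoint generator by the Floquet--Bloch transform and discard everything but the first Bloch wave at small quasi-momentum. The homogenized equation, the corrector and the effective initial datum are then read on the eigenvalue, the eigenvector and the adjoint eigenvector. The use of Bloch waves for nonlinear stability goes back to Schneider \cite{Sch96,Sch98}.

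Three points are specific to our problem. First, the spectrum has to be kept away from the imaginary axis for all Floquet exponents, with the sharp constant $\sqrt2$. Second, because of the pressure, the fibers are not continuous at zero quasi-momentum. Finally, the nonlinearity is critical in the plane. The term $-\frac{R^2}2v_2^2$ in \eqref{def-mu}, and with it the cancellation \eqref{cancel}, are identified by going one order further in the adjoint eigenvector.

\subsection{Organisation of the paper}

Section \ref{sec-lin} contains the estimates for bounded times and the Floquet--Bloch decomposition of $\Lc$. In Section \ref{sec-spec} we prove the spectral stability of all the fibers, which leaves only the low frequencies. These are analysed in Section \ref{sec-low}. The three theorems are proved in Section \ref{sec-nonlin}.

\section{The linearized operator}\label{sec-lin}

Unless otherwise stated, the constants implicit in $\lesssim$ and $O(\cdot)$, as well as $c,C>0$, only depend on $R$.

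\subsection{Estimates for bounded times}

The operator $\Lc$ differs from the Laplacian by a term of order one with smooth bounded coefficients. It generates an analytic semigroup on $\Hc$, and $e^{t\Lc}\PP$ is bounded from $H^{-k}$ to $H^k$ for all $t>0$ and $k\geq0$. For $t_0\leq t\leq t_0+1$ the energy method gives
\begin{equation}\label{loc-lin}
\Big\Vert\int_{t_0}^te^{(t-s)\Lc}\PP\divg F(s)\,ds\Big\Vert_X\lesssim\nr F_{L^2(t_0,t;H^{d-2})}.
\end{equation}

The classical local theory for the Navier--Stokes equation is not affected by the linear terms. The problem \eqref{NS} has a unique maximal solution in $C([0,T);X)\cap L^2_{\rm loc}([0,T);H^{d-1})$, and it satisfies the Duhamel formula. There is $\e_1>0$ such that, if $\nr{u(t_0)}_X\leq\e_1$, the solution extends to $[t_0,t_0+1]$, and its norms in $L^\infty X$ and $L^2H^{d-1}$ on this interval are $O(\nr{u(t_0)}_X)$. We have $\nr{u\otimes u}_X\lesssim\nr u_X\nr u_{H^{d-1}}$ and $\nr{u\otimes u}_1\lesssim\nr u_X^2$. Hence, as long as $\nr u_X\leq\e_1$,
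\begin{equation}\label{duhamel}
\nr{u(t)-e^{t\Lc}\uin}_X\lesssim\int_0^{t_-}K(t-s)\nr{u(s)}_X^2\,ds+\nr{u(t_-)}_X^2,
\end{equation}
where
\[
t_-=\max(t-1,0),\qquad K(t)=\nr{e^{t\Lc}\PP\divg}_{L^1\to X}.
\]

If $d=2$ all the solutions are global by \eqref{energy}. If moreover $\uin\in L^4$, the solutions of \eqref{NS} and \eqref{hom} are continuous in time with values in $L^4$. Finally, the estimates of the heat kernel and the Duhamel formula give, for $d=2$ and $0<t\leq1$,
\begin{equation}\label{short}
\nr{e^{t\Lc}f}_4\lesssim\min\big(\nr f_4,\,t^{-\frac14}\nr f_2\big),\qquad
\nr{e^{t\Lc}\PP\divg F}_4\lesssim t^{-\frac34}\nr F_2 .
\end{equation}
In particular $\nr{e^{t\Lc}f}_4\lesssim e^{Ct}\nr f_4$ for all $t\geq0$.

\subsection{Floquet--Bloch decomposition}

We endow $\T=\R/2\pi\Z$ with its probability measure, and we denote by $\hat\f(n)$ the Fourier coefficients of a function $\f$ on $\T$. Inner products are antilinear on the right. Let $\Sigma=\{\s\in\R^d:\abs{\s_2}\leq\frac12\}$. For a function $f$ on $\R^d$ with Fourier transform $\hat f$ and for $\s\in\Sigma$ we set
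\[
f^\s(y)=\sum_{n\in\Z}\hat f(\s+ne_2)e^{iny},\qquad y\in\T .
\]
This transform commutes with the multiplication by $2\pi$-periodic functions of $x_2$, and it turns $\nabla$ into $\nabla_\s=i\s+e_2\partial_y$. We have
\begin{equation}\label{bloch}
\nr f_2^2=\frac1{(2\pi)^d}\int_\Sigma\nr{f^\s}_{L^2(\T)}^2d\s,\qquad
\abs{\innp{f^\s}\psi}\leq\nr f_1\nr\psi_{L^\infty(\T)} .
\end{equation}
The Fourier coefficients of a function in $H^1(\T)$ belong to $\ell^{4/3}$, so the Hausdorff--Young inequality gives
\begin{equation}\label{HY}
\nr f_4\lesssim\Big(\int_\Sigma\nr{f^\s}_{H^1(\T)}^{4/3}\,d\s\Big)^{3/4}.
\end{equation}

For $\s\neq0$ let $\Hc_\s=\{\f\in L^2(\T;\C^d):\nabla_\s\cdot\f=0\}$, and let $\PP_\s$ be the orthogonal projection on this space. Then $(\Lc f)^\s=L_\s f^\s$, where
\[
L_\s\f=\nabla_\s\cdot\nabla_\s\f-R\,\PP_\s\big(i\s_1\sin(y)\f+\cos(y)\f_2e_1\big).
\]
This operator has a compact resolvent on $\Hc_\s$. Since $\abs{\s+ne_2}\geq\abs\s$, it satisfies
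\begin{equation}\label{num-range}
\Re\innp{L_\s\f}\f\leq\big(\tfrac R2-\abs\s^2\big)\nr\f^2 .
\end{equation}

Assume that $d=2$. We write $\s=(\alpha,\beta)$, $\xi^\perp=(-\xi_2,\xi_1)$ and
\[
k_n=(\alpha,\beta+n),\qquad\kk_n=\abs{k_n}^2,\qquad b_n=1-\frac1{\kk_n},\qquad g=\frac{R\alpha}2 .
\]
We identify $\Hc_\s$ with $\ell^2(\Z)$ by $\hat\f(n)=a_nk_n^\perp/\abs{k_n}$. The Fourier coefficients of the vorticity are then $i\abs{k_n}a_n$. On the vorticity, $\Lc$ acts as $\Delta-R\sin(x_2)\partial_1(1+\Delta^{-1})$. Therefore $L_\s$ is the real tridiagonal matrix $A=A(\alpha,\beta,R)$ given by
\begin{equation}\label{matrix}
(Aa)_n=-\kk_na_n+\frac g{\abs{k_n}}\big(b_{n+1}\abs{k_{n+1}}a_{n+1}-b_{n-1}\abs{k_{n-1}}a_{n-1}\big).
\end{equation}
This makes sense for any real $R$.

For $d=3$ we use the transformation of Squire \cite{Squ33}. We write $(\s_1,\s_3)=\alpha(\cos\vartheta,\sin\vartheta)$ with $\alpha\geq0$, and $\beta=\s_2$. Let $e=(\cos\vartheta,0,\sin\vartheta)$ and $e'=(-\sin\vartheta,0,\cos\vartheta)$. We decompose $\f=\f'+we'$, where $\f'$ takes values in the plane spanned by $e$ and $e_2$. The projection $\PP_\s$ acts on $\f'$ as in dimension two and leaves $w$ unchanged, and $e_1=\cos\vartheta\,e-\sin\vartheta\,e'$. Thus
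\begin{equation}\label{squire}
L_\s\begin{pmatrix}\f'\\w\end{pmatrix}=
\begin{pmatrix}A(\alpha,\beta,R\cos\vartheta)\f'\\ Sw+R\sin\vartheta\cos(y)\f_2\end{pmatrix},
\qquad S=\nabla_\s\cdot\nabla_\s-iR\s_1\sin(y).
\end{equation}
The spectrum of $L_\s$ is the union of the spectra of the two diagonal blocks, and the eigenvalues of $S$ have real part at most $-\abs\s^2$.

\section{Reduction to a low frequency analysis}\label{sec-spec}

The starting point of the next proof is the balance between energy and enstrophy, already used in \cite{MS61,Yud65}. For $\beta=0$ only one Fourier mode enters this balance with a negative sign. For $\beta\neq0$ there may be two of them, and this is the case which requires a new argument.

\begin{proposition}\label{prop-spec}
Let $\abs R\leq\sqrt2$, $\abs\beta\leq\frac12$ and $(\alpha,\beta)\neq0$. Then all the eigenvalues of $A(\alpha,\beta,R)$ have a negative real part.
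\end{proposition}

\begin{proof}
\stepp If $g=0$ the eigenvalues are the numbers $-\kk_n<0$. The parameter $R$ multiplies a bounded operator, so the eigenvalues with non-negative real part remain in a bounded set and depend continuously on $R$. It is thus enough to exclude an eigenvalue $\lambda=i\tau$, $\tau\in\R$, when $0<g^2\leq\alpha^2/2$.

Let $(a_n)$ be a corresponding eigenvector, $\om_n=\abs{k_n}a_n$ and $z_n=b_n\om_n$. Then
\begin{equation}\label{eig}
(\lambda+\kk_n)\om_n=g(z_{n+1}-z_{n-1}),\qquad n\in\Z .
\end{equation}
Replacing $\om_n$ by $(-1)^n\om_n$ or by $\om_{-n}$, we can assume that $g>0$ and $0\leq\beta\leq\frac12$. We multiply \eqref{eig} by $\overline{z_n}$ and take the real part. With $J_n=g\,\Re(z_{n+1}\overline{z_n})$ we get
\begin{equation}\label{flux}
(\kk_n-1)\abs{\om_n}^2=J_n-J_{n-1},\qquad\text{hence}\qquad\sum_{n\in\Z}(\kk_n-1)\abs{\om_n}^2=0 .
\end{equation}
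If $\kk_0\geq1$ then $\kk_n\geq1$ for all $n$. In this case $z=0$, and $\om=0$ by \eqref{eig}. So $\kk_0<1$ and $g^2\leq\kk_0/2<\frac12$.

\stepp For $n\geq1$ we have $\kk_n>1$, and by \eqref{flux}
\[
(\kk_n-1)\abs{\om_n}^2\leq\sum_{m\geq n}(\kk_m-1)\abs{\om_m}^2=-J_{n-1}\leq g\,b_n\abs{z_{n-1}}\abs{\om_n}.
\]
This gives
\begin{equation}\label{tail}
\abs{\om_n}\leq\frac{g\abs{z_{n-1}}}{\kk_n},\qquad
\sum_{m\geq n}(\kk_m-1)\abs{\om_m}^2\leq\frac{b_n}{\kk_n}\,g^2\abs{z_{n-1}}^2 .
\end{equation}
The symmetric estimates hold for the indices $n\leq-2$. The second one also holds for $n=-1$ if $\kk_{-1}\geq1$. Since $b_n/\kk_n\leq\frac14$, we have in particular
\begin{equation}\label{tail2}
\abs{z_{\pm2}}\leq\frac g4\abs{z_{\pm1}},\qquad
\sum_{\pm m\geq2}(\kk_m-1)\abs{\om_m}^2\leq\frac{g^2}4\abs{z_{\pm1}}^2 .
\end{equation}

Suppose that $z_0=0$. Then $\om_0=0$, and $\om_n=0$ for $n\geq1$ by \eqref{tail}. Equation \eqref{eig} for $n=0$ gives $z_{-1}=0$, so $\om_n=0$ for $n\leq-2$ by \eqref{tail2}. Finally \eqref{eig} for $n=-1$ gives $\om_{-1}=0$, which is absurd. We can therefore normalize by $g\abs{z_0}=1$, that is $\abs{\om_0}=\kk_0/(g(1-\kk_0))$. By \eqref{flux},
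\begin{equation}\label{E-big}
E:=\sum_{n\neq0}(\kk_n-1)\abs{\om_n}^2=(1-\kk_0)\abs{\om_0}^2=\frac{\kk_0^2}{g^2(1-\kk_0)}>2\kk_0 .
\end{equation}
We are going to prove that $E\leq2\kk_0$. Notice that $\kk_{\pm1}=1+\kk_0\pm2\beta$. If $\kk_{-1}\geq1$, then \eqref{tail} and its symmetric version directly give
\[
E\leq\frac{b_1}{\kk_1}+\frac{b_{-1}}{\kk_{-1}}\leq(\kk_1-1)+(\kk_{-1}-1)=2\kk_0 .
\]

\stepp From now on $\rho:=1-\kk_{-1}=2\beta-\kk_0$ is positive. Since $\kk_{-1}\geq\alpha^2+\frac14$, we have $\abs{b_{-1}}\leq4\rho\leq3$. Let $Y_\pm=\abs{\om_{\pm1}}$. By \eqref{eig} for $n=\pm1$ and \eqref{tail2},
\begin{equation}\label{Ypm}
\big|\abs{\lambda+\kk_{\pm1}}Y_\pm-1\big|\leq\frac{g^2}4\abs{b_{\pm1}}Y_\pm .
\end{equation}
In particular $Y_\pm>0$. We claim that $Y_+\leq Y_-$.

We first check that $\abs\tau<2$. Otherwise \eqref{Ypm} gives $Y_\pm\leq(2-\frac38)^{-1}<1$. Then \eqref{eig} for $n=0$ yields $\abs\tau\abs{\om_0}<4g$, so $\abs\tau<4g^2/\kk_0\leq2$, a contradiction. It follows that
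\[
\abs{\lambda+\kk_1}-\abs{\lambda+\kk_{-1}}=\frac{8\beta(1+\kk_0)}{\abs{\lambda+\kk_1}+\abs{\lambda+\kk_{-1}}}\geq\frac{8\beta(1+\kk_0)}{6+2\kk_0}\geq\frac{4\beta}3 .
\]
On the other hand, since $g^2\leq\kk_{-1}/2$,
\[
\frac{g^2}4\big(b_1+\abs{b_{-1}}\big)=\frac{g^2}4\Big(\frac1{\kk_{-1}}-\frac1{\kk_1}\Big)=\frac{g^2\beta}{\kk_1\kk_{-1}}\leq\frac\beta2 .
\]
With \eqref{Ypm} we obtain the claim:
\[
\frac1{Y_+}\geq\abs{\lambda+\kk_1}-\frac{g^2}4b_1\geq\abs{\lambda+\kk_{-1}}+\frac{g^2}4\abs{b_{-1}}\geq\frac1{Y_-}.
\]

\stepp By \eqref{tail2}, $g^2\leq\kk_0/2$ and $\abs{b_{-1}}\leq4\rho$, we have
\[
E\leq\Big(\kk_1-1+\frac{\kk_0b_1^2}8\Big)Y_+^2-\big(\rho-2\kk_0\rho^2\big)Y_-^2 .
\]
The last bracket is positive, because $2\kk_0\rho\leq2\kk_0(1-\kk_0)\leq\frac12$. So we can replace $Y_-$ by $Y_+$. We have $\kk_1-1-\rho=2\kk_0$, and $Y_+\leq1/\kk_1$ by \eqref{tail}. Hence
\[
E\leq\frac{2\kk_0}{\kk_1^2}\Big(1+\frac{b_1^2}{16}+\rho^2\Big).
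\]
Since $b_1^2\leq\kk_1-1$ and $\rho\leq\kk_1-1$, the bracket is at most $\kk_1^2$. Thus $E\leq2\kk_0$, in contradiction with \eqref{E-big}.
\end{proof}

Away from $\s=0$, information on the spectrum gives uniform bounds on the propagators.

\begin{proposition}\label{prop-high}
Let $d\in\{2,3\}$, $R>0$ and $r>0$. Let $\Lambda'\in\R$ be greater than the real parts of all the eigenvalues of $L_\s$, for all $\s\in\Sigma$ with $\abs\s\geq r$. Then there exists $C>0$ such that $\nr{e^{tL_\s}}\leq Ce^{\Lambda't}$ for $t\geq0$ and $\abs\s\geq r$. If $R\leq\sqrt2$, this holds for some $\Lambda'<0$.
\end{proposition}

\begin{proof}
For large $\abs\s$ we use \eqref{num-range}. The remaining parameters $(\alpha,\beta)$, or $(\alpha,\beta,\vartheta)$, form a compact set. In the coordinates of \eqref{matrix} and \eqref{squire}, the compact operator $e^{L_\s}$ depends continuously on these parameters in norm. Its spectral radius is smaller than $e^{\Lambda'}$. So each parameter has a neighborhood on which $\nr{e^{NL_\s}}\leq e^{\Lambda'N}$ for some integer $N$, and we conclude with a finite covering. If $R\leq\sqrt2$, then by Proposition \ref{prop-spec} and \eqref{squire} the spectral radius is smaller than 1. By upper semicontinuity, its supremum over the compact set is also smaller than 1.
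\end{proof}

\section{Low frequency analysis}\label{sec-low}

\subsection{The first Bloch waves}

The operator $L_\s$ has no limit as $\s\to0$, but it has one in each direction.

\begin{proposition}\label{prop-proj}
Let $d\in\{2,3\}$. There exists $r\in(0,\frac14]$ such that for $0<\abs\s\leq r$ the operator $L_\s$ has a spectral projection $\Pi_\s$ of rank $d-1$ with
\[
\nr{\Pi_\s}\lesssim1,\qquad\nr{L_\s\Pi_\s}\lesssim\abs\s,\qquad\nr{e^{tL_\s}(1-\Pi_\s)}\lesssim e^{-t/2}.
\]
For each $\xi\in\C^d$ with $\s\cdot\xi=0$, there is a unique element of $\Ran\,\Pi_\s$ and a unique element of $\Ran\,\Pi_\s^*$ with mean value $\xi$. In $H^2(\T)$ they are respectively of the form
\begin{equation}\label{ranges}
W(y)\xi+O(\abs\s\abs\xi)\qquad\text{and}\qquad\xi+O(\abs\s\abs\xi).
\end{equation}
All this is uniform for $R$ in a bounded subset of $\R$.
\end{proposition}

\begin{proof}
For $k\geq0$ we denote by $h^k$ the space $\ell^2$ with weight $(1+\abs n)^k$. Let $d=2$ and $\theta=\s/\abs\s$. We have $\kk_n=n^2+O(\abs\s(1+\abs n))$, $b_{\pm1}=\pm2\beta+O(\abs\s^2)$ and $gb_0\abs{k_0}=-\frac12R\theta_1(1-\kk_0)$. By \eqref{matrix},
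\begin{equation}\label{entries}
A_{\pm1,0}=\pm\frac{R\theta_1}2+O(\abs\s),\qquad A_{0,\pm1}=R\theta_1\beta+O(\abs\s^2),
\end{equation}
and all the other off-diagonal entries are $O(\abs\s)$. For $n\neq0$ we also have $k_n^\perp/\abs{k_n}=-\operatorname{sgn}(n)e_1+O(\abs\s)$.

It follows that, in the coordinates $(a_n)$, we have $L_\s=L^0+O(\abs\s)$ from $h^1$ to $\ell^2$, and similarly for the adjoints. Here $L^0$ only depends on the direction of $\s$, and in the limiting basis it reads
\[
L^0\f=\f''-R\cos(y)\,\hat\f_2(0)\,e_1 .
\]
It acts on the fields $\f$ whose mean value is orthogonal to $\s$ and whose second component is constant. By \eqref{squire}, the same statements hold for $d=3$.

The operator $L^0$ is triangular, with spectrum $\{-n^2:n\in\Z\}$. Its range consists of the fields of mean value zero, and its kernel is $\{W\xi:\s\cdot\xi=0\}$. So 0 is a semisimple eigenvalue, and the kernel of the adjoint consists of the constant fields. The resolvent of $L^0$ is bounded from $\ell^2$ to $h^2$ on the circle $\abs z=\frac12$, uniformly with respect to the direction. We define $\Pi_\s$ by the Riesz integral on this circle (see \cite{Kat80}). Then $\Pi_\s$ and $\Pi_\s^*$ differ from the corresponding projections for $L^0$ by $O(\abs\s)$, as operators from $\ell^2$ to $h^2$. This gives \eqref{ranges} and the first two estimates. Finally $e^{L_\s}=e^{L^0}+O(\abs\s)$, and the spectrum of $e^{L^0}$ is contained in $\{1\}\cup[0,e^{-1}]$. The Cauchy formula for the powers of $e^{L_\s}$ on the circle $\abs z=e^{-1/2}$ gives the last estimate.
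\end{proof}

For $\psi\in\Hc_\s\cap H^1(\T)$ we have
\begin{equation}\label{ibp}
\innp{(\PP\divg F)^\s}\psi=-\innp{F^\s}{\nabla_\s\psi},\qquad(\nabla_\s\psi)_{jk}=i\s_k\psi_j+\delta_{k2}\,\partial_y\psi_j .
\end{equation}
If $\psi\in\Ran\,\Pi_\s^*$, then by \eqref{ranges} $\nr\psi_{L^\infty}\lesssim\nr\psi$ and $\nr{\nabla_\s\psi}_{L^\infty}\lesssim\abs\s\nr\psi$. With \eqref{bloch} we deduce
\begin{equation}\label{gain}
\begin{aligned}
\nr{\Pi_\s f^\s}_{H^2(\T)}&\lesssim\min\big(\nr{f^\s},\nr f_1\big),\\
\nr{\Pi_\s(\PP\divg F)^\s}_{H^2(\T)}&\lesssim\abs\s\min\big(\nr{F^\s},\nr F_1\big).
\end{aligned}
\end{equation}
The factor $\abs\s$ reflects the conservation of momentum.

We now look more closely at the planar case. Then $\Pi_\s$ corresponds to a simple eigenvalue $\lambda_\s$, which is real because $A$ is real. We write
\[
\Pi_\s\f=\innp\f{\Psi_\s}\Phi_\s,
\]
where $\Psi_\s$ has mean value $\theta^\perp$. Since $\innp{\Phi_\s}{\Psi_\s}=1$, we get from \eqref{ranges} that $\Phi_\s=W\theta^\perp+O(\abs\s)$ in $H^2(\T)$.

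\begin{proposition}\label{prop-exp}
Let $d=2$. As $\s\to0$, uniformly for bounded $R$, we have $\lambda_\s=-\mu(\s)+O(\abs\s^4)$ and, in $H^2(\T)$,
\begin{equation}\label{Psi}
\Psi_\s=\theta^\perp+2iR\,\alpha\,(\theta^\perp)_1\sin(y)\,e_1+O(\abs\s^2).
\end{equation}
Moreover, choosing $r$ smaller if necessary, there exists $c>0$ such that for $\abs R\leq\sqrt2$ and $0<\abs\s\leq r$
\begin{equation}\label{lambda-neg}
\lambda_\s\leq-c\big(\beta^2+(2-R^2)\alpha^2+\alpha^4\big).
\end{equation}
\end{proposition}

\begin{proof}
\stepp We write $\lambda=\lambda_\s=O(\abs\s)$ and we normalize the eigenvector by $a_0=1$. With the notation of \eqref{eig} we have $\om_0=\abs\s$ and $\om_{\pm1}=O(1)$. The equations \eqref{eig} for $\pm n\geq2$ form a diagonally dominant system with source $\mp gz_{\pm1}$, so $z_{\pm2}=O(\abs g\abs{b_{\pm1}})$. We insert the equations for $n=\pm1$ in the equation for $n=0$. Since $b_{\pm1}=O(\abs\beta+\kk_0)$, this gives
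\[
\lambda+\kk_0=\frac{g^2(1-\kk_0)}{\kk_0}\Big(\frac{b_1}{\lambda+\kk_1}+\frac{b_{-1}}{\lambda+\kk_{-1}}\Big)+O\big(\kk_0\beta^2+\kk_0^3\big).
\]
The bracket is $h(\kk_0+2\beta)+h(\kk_0-2\beta)$, where
\[
h(x)=\frac x{(1+x)(1+x+\lambda)}=\frac x{1+\lambda}-\big(2+O(\lambda)\big)x^2+c_\lambda x^3+O(x^4)
\]
and $c_\lambda$ is bounded and independent of $x$. So it is equal to $2\kk_0-4\kk_0^2-16\beta^2+O(\kk_0\abs\lambda+\kk_0\beta^2+\kk_0^3)$. We obtain
\[
\lambda=-\tilde\mu+O\big(\kk_0\abs\lambda+\kk_0\beta^2+\kk_0^3\big),\qquad\tilde\mu:=\mu(\s)+\frac32R^2\alpha^2\kk_0 .
\]
This implies first that $\lambda=O(\kk_0)$, and then that $\lambda=-\mu(\s)+O(\kk_0^2)$.

If $\abs R\leq\sqrt2$ we have
\[
\tilde\mu\geq\beta^2+\Big(1-\frac{R^2}2+\frac{3R^2}2\kk_0\Big)\alpha^2\geq\beta^2+\kk_0\alpha^2 .
\]
Then $\kk_0\beta^2+\kk_0^3\leq2\kk_0\tilde\mu$, so $\lambda=-\tilde\mu(1+O(\kk_0))$, and \eqref{lambda-neg} follows.

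\stepp Let $(p_n)$ be the coordinates of $\Psi_\s$. We have $p_0=1$, and $(p_n)_{n\neq0}=O(\abs\s)$ by \eqref{ranges}. For $n\neq0$ the adjoint equation reads $(\lambda+\kk_n)p_n=A_{0,n}+O(\abs\s^2)$, where the remainder is measured in $\ell^2$. By \eqref{entries} we get $p_{\pm1}=R\theta_1\beta+O(\abs\s^2)$, and the other coordinates are $O(\abs\s^2)$ in $h^2$. Thus $\Psi_\s=\theta^\perp-2iR\theta_1\beta\sin(y)e_1+O(\abs\s^2)$. This is \eqref{Psi}, since $-\theta_1\beta=\alpha(\theta^\perp)_1$.
\end{proof}

\subsection{Decay of the propagator}

In this paragraph $0<R\leq\sqrt2$ and $d\in\{2,3\}$. We set
\[
q(\s)=(2-R^2)\s_1^2+\s_1^4+\sum_{j=2}^d\s_j^2 .
\]

\begin{lemma}\label{lem-block}
For $0<\abs\s\leq r$ and $t\geq0$ we have $\nr{e^{tL_\s}\Pi_\s}\lesssim e^{-ctq(\s)}$.
\end{lemma}

\begin{proof}
For $d=2$ this is \eqref{lambda-neg}. Let $d=3$. We parametrize $\Ran\,\Pi_\s$ by the mean value, so that $L_\s$ is represented by a $2\times2$ matrix. Let $\f\in\Ran\,\Pi_\s$ have mean value $\xi$. The mean value of $L_\s\f$ is the projection on the orthogonal of $\s$ of
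\[
-\abs\s^2\xi-i\Big(\int_\T(U\otimes\f+\f\otimes U)\Big)\s .
\]
The field $U\otimes W\xi$ has mean value zero, so by \eqref{ranges} the matrix is $O(\abs\s^2)$.

By \eqref{squire} this matrix is triangular. One diagonal entry is an eigenvalue of $S$, with real part at most $-\abs\s^2$. The other one is the first eigenvalue of $A(\alpha,\beta,R\cos\vartheta)$. Since $(2-R^2\cos^2\vartheta)\alpha^2=(2-R^2)\s_1^2+2\s_3^2$, it is at most $-cq(\s)$ by \eqref{lambda-neg}. We can assume that $cq(\s)\leq\abs\s^2/2$. The off-diagonal entry of the exponential is then bounded by
\[
C\abs\s^2\int_0^te^{-\abs\s^2(t-s)}e^{-csq(\s)}\,ds\leq2Ce^{-ctq(\s)} .\qedhere
\]
\end{proof}

Let $\Pi$ be the projection on $\Hc$ whose fiber is $\Pi_\s$ if $\abs\s\leq r$ and 0 otherwise. By Propositions \ref{prop-high} and \ref{prop-proj} we have $\nr{e^{t\Lc}(1-\Pi)}\lesssim e^{-ct}$ on $\Hc$. Composing on both sides with the smoothing operator $e^{\Lc/2}$, we get
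\begin{equation}\label{stable}
\nr{e^{t\Lc}(1-\Pi)\PP}_{H^{-3}\to H^1}\lesssim e^{-ct},\qquad t\geq1 .
\end{equation}

\begin{proposition}\label{prop-decay}
Let $a$ be given by \eqref{def-a}. For $f\in X\cap L^1$ and $t\geq0$ we have
\[
\nr{e^{t\Lc}f}_X\lesssim\jap t^{-a}\big(\nr f_1+\nr f_X\big),
\]
and $K(t)\lesssim t^{-a-\frac14}$ for $t\geq1$.
\end{proposition}

\begin{proof}
We can assume that $t\geq1$. Since $L^1\subset H^{-2}$, the contribution of $1-\Pi$ is estimated by \eqref{stable}. For the contribution of $\Pi$ we use \eqref{bloch}, \eqref{gain}, Lemma \ref{lem-block}, and
\[
\big\Vert\abs\s^je^{-ctq(\s)}\big\Vert_{L^2(\R^d)}\lesssim t^{-a-\frac j4},\qquad j\in\{0,1\}.
\]
This last bound follows by rescaling. If $R=\sqrt2$ we rescale $\s_1$ by $t^{-1/4}$ and the other variables by $t^{-1/2}$. If $R<\sqrt2$ we rescale all the variables by $t^{-1/2}$.
\end{proof}

\subsection{Comparison with the homogenized propagator}

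In this paragraph $d=2$ and $0<R<\sqrt2$. Then $\mu(\s)$ and $-\lambda_\s$ are both comparable to $\abs\s^2$. By the Mikhlin theorem and the Hausdorff--Young inequality, $e^{-t\mu(D)}$ satisfies the estimates \eqref{short} for all $t>0$. Its restriction to frequencies bounded away from 0 satisfies the estimates from $L^2$ to $L^4$ with an additional factor $e^{-ct}$.

\begin{proposition}\label{prop-comp}
For $t>0$, $f\in\Hc$ and $F\in L^2$ we have
\begin{gather}
\nr{e^{t\Lc}f}_4\lesssim t^{-\frac14}\nr f_2,\qquad\nr{e^{t\Lc}\PP\divg F}_4\lesssim t^{-\frac34}\nr F_2,\label{L4}\\
\nr{e^{t\Lc}f-We^{-t\mu(D)}f}_4\lesssim t^{-\frac34}\nr f_2 .\label{comp1}
\end{gather}
If $v\in L^4$ and $\hat v$ is supported in $\{\abs\xi\leq\frac18\}$, then
\begin{equation}\label{comp2}
\nr{e^{t\Lc}\PP\divg(Wv\otimes Wv)-We^{-t\mu(D)}\PP\divg Q(v)}_4\lesssim t^{-\frac34}\jap t^{-\frac12}\nr v_4^2 .
\end{equation}
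Finally, $e^{t\Lc}$ is uniformly bounded on $\Hc$ and goes strongly to $0$ as $t\to+\infty$, and \eqref{loc-lin} holds for all $t\geq t_0$.
\end{proposition}

\begin{proof}
\stepp For $t\leq1$ the estimates \eqref{L4}--\eqref{comp2} follow from \eqref{short}. Let $t\geq1$. The contribution of $1-\Pi$ in $e^{t\Lc}$ and the contribution of the frequencies $\abs\xi\geq r$ in $e^{-t\mu(D)}$ are exponentially small. What remains has a Bloch transform supported in $\{\abs\s\leq r\}$. By \eqref{HY} and the H\"older inequality, a Bloch transform bounded in $H^1(\T)$ by $\abs\s^je^{-ct\abs\s^2}\gamma(\s)$ corresponds to a function whose $L^4$ norm is $O(t^{-\frac14-\frac j2}\nr\gamma_{L^2})$. With \eqref{gain}, this proves \eqref{L4}.

By Proposition \ref{prop-exp} we have $\abs{e^{t\lambda_\s}-e^{-t\mu(\s)}}\lesssim\abs\s^2e^{-ct\abs\s^2}$. For \eqref{comp1} the Bloch transform to be estimated is
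\[
e^{t\lambda_\s}\innp{f^\s}{\Psi_\s}\Phi_\s-e^{-t\mu(\s)}\big(\theta^\perp\cdot\hat f(\s)\big)W\theta^\perp .
\]
Since $\hat f(\s)$ is the mean value of $f^\s$, it is $O(\abs\s e^{-ct\abs\s^2}\nr{f^\s})$, and \eqref{comp1} follows.

\stepp Let $G=v\otimes v$ and $F=Wv\otimes Wv$. Since $\hat G$ is supported in $\{\abs\xi\leq\frac14\}$, we have $F^\s=W\hat G(\s)W^{\mathsf T}$. By \eqref{def-W},
\[
\int_\T F^\s=\hat G(\s)+\frac{R^2}2\hat G_{22}(\s)\,e_1\otimes e_1,\qquad
\int_\T\cos(y)F^\s_{12}=-\frac R2\hat G_{22}(\s).
\]
By \eqref{Psi},
\[
\nabla_\s\Psi_\s=i\,\theta^\perp\otimes\s+2iR\alpha(\theta^\perp)_1\cos(y)\,e_1\otimes e_2+O(\abs\s^2).
\]
Then \eqref{ibp} gives
\begin{align*}
\innp{(\PP\divg F)^\s}{\Psi_\s}
&=i\,\theta^\perp\cdot\hat G(\s)\s+i\Big(\frac{R^2}2-R^2\Big)\alpha(\theta^\perp)_1\hat G_{22}(\s)+O\big(\abs\s^2|\hat G(\s)|\big)\\
&=\theta^\perp\cdot\widehat{\divg Q(v)}(\s)+O\big(\abs\s^2|\hat G(\s)|\big).
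\end{align*}
The main term is $O(\abs\s|\hat G(\s)|)$. So the Bloch transform to be estimated in \eqref{comp2} is $O(\abs\s^2e^{-ct\abs\s^2}|\hat G(\s)|)$, and we conclude with $j=2$.

\stepp The boundedness and the strong decay of $e^{t\Lc}$ follow from the bounds on the fibers and dominated convergence. In \eqref{loc-lin} it remains to consider the times $s\leq t-1$. For the contribution of $1-\Pi$ we use \eqref{stable}. For the contribution of $\Pi$ we use \eqref{gain} and the Cauchy--Schwarz inequality in each fiber, since $\int_0^\infty\abs\s^2e^{-2cs\abs\s^2}ds\lesssim1$.
\end{proof}

\section{The nonlinear problem}\label{sec-nonlin}

\subsection{The stability threshold}

\begin{proof}[Proof of Theorem \ref{th-stab}]
In all cases we have $a\geq\frac38$. Splitting the integral at $s=t/2$, we get
\[
\int_0^t\jap{t-s}^{-a-\frac14}\jap s^{-2a}ds
\lesssim\jap t^{-a-\frac14}\int_0^t\jap s^{-\frac34}ds+\jap t^{-2a}\int_0^t\jap s^{-\frac58}ds
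\lesssim\jap t^{-a}.
\]
Let $N(T)=\sup_{t\leq T}\jap t^a\nr{u(t)}_X$. By \eqref{duhamel} and Proposition \ref{prop-decay}, as long as $N(T)\leq\e_1$ we have
\[
N(T)\lesssim\nr\uin_1+\nr\uin_X+N(T)^2 .
\]
The function $N$ is continuous. If $\e$ is small enough, it follows that $N(T)\lesssim\nr\uin_1+\nr\uin_X$ on the whole interval of existence. In particular the solution remains in the ball of radius $\e_1$ of $X$, so it is global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-instab}]
\stepp Let $\Lambda$ be the supremum of the real parts of the eigenvalues of all the operators $L_\s$. It is finite by \eqref{num-range}. For $\s=\alpha e_1$, Proposition \ref{prop-exp} gives an eigenvalue $(\frac{R^2}2-1)\alpha^2+O(\alpha^4)$, so $\Lambda>0$. We set $\eta=\Lambda/10$ and $\gamma=\Lambda-2\eta$.

By Proposition \ref{prop-proj} we have $\nr{e^{tL_\s}}\lesssim e^{C\abs\s t}$ for small $\s$. With Proposition \ref{prop-high} we get $\nr{e^{t\Lc}}\lesssim e^{(\Lambda+\eta)t}$ on $\Hc$. By smoothing, $K(t)\lesssim e^{(\Lambda+\eta)t}$ for $t\geq1$.

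We choose $\s_0$ such that $L_{\s_0}$ has an eigenvalue with real part greater than $\Lambda-\eta$. By continuity we can assume that $\alpha\neq0$ and $\abs\beta<\frac12$ at $\s_0$. For $\s$ close to $\s_0$, let $\tilde\Pi_\s$ be the Riesz projection associated with a small circle around this eigenvalue, contained in $\{\Re z>\Lambda-\eta\}$. Then $\nr{e^{tL_\s}\f}\gtrsim e^{(\Lambda-\eta)t}\Vert\tilde\Pi_\s\f\Vert$. One of the basis vectors used in \eqref{matrix} or \eqref{squire} is not annihilated by $\tilde\Pi_{\s_0}$. Let $f^\s$ be this vector multiplied by a smooth cut-off supported near $\s_0$. Then $\hat f\in C_0^\infty$, $f$ is divergence free, and $\nr{e^{t\Lc}f}_2\gtrsim e^{(\Lambda-\eta)t}$.

For $u_*$ equal to the real part or to the imaginary part of $f$, the function $e^{-\gamma t}N(t)$ is unbounded, where $N(t)=\nr{e^{t\Lc}u_*}_2$. So there are arbitrarily large times $T$ such that
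\[
N(t)\leq e^{-\gamma(T-t)}N(T),\qquad0\leq t\leq T .
\]

\stepp Let $T$ be such a time, let $\e_0>0$, and let $\uin=\e_0u_*/N(T)$. By smoothing there is $C_1$, independent of $T$ and $\e_0$, such that $\nr{e^{t\Lc}\uin}_X\leq C_1\e_0e^{-\gamma(T-t)}$ on $[0,T]$. We assume that $2C_1\e_0\leq\e_1$. As long as $t\leq T$ and $\nr{u(t)}_X\leq2C_1\e_0e^{-\gamma(T-t)}$, the estimate \eqref{duhamel} and the inequality $2\gamma>\Lambda+\eta$ give
\[
\nr{u(t)-e^{t\Lc}\uin}_X\leq C_2\,\e_0^2\,e^{-2\gamma(T-t)},
\]
with $C_2$ independent of $T$ and $\e_0$. If $\e_0$ is small enough, these bounds thus persist up to time $T$, and $\nr{u(T)}_2\geq\e_0-C_2\e_0^2\geq\e_0/2$. Since $N(T)\to+\infty$ along the chosen times, the theorem follows.
\end{proof}

\subsection{Perturbations of arbitrary energy}

We finally prove Theorem \ref{th-hom}. We use the $L^4$ setting of Kato \cite{Kat84} and a subdivision of the time axis, as is usual for the stability of large solutions (see \cite{GIP03}). Let $k(t)=t^{-3/4}$, and let $*$ denote the convolution on $\R_+$. For $4\leq p<\infty$, the Hardy--Littlewood--Sobolev and H\"older inequalities give
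\begin{equation}\label{HLS}
\nr{k*(m\phi)}_{L^p}\leq C_p\nr m_{L^4}\nr\phi_{L^p}.
\end{equation}

\begin{lemma}\label{lem-gron}
Let $4\leq p<\infty$ and $B>0$. There exists $C(B,p)$ with the following property. If $T>0$ and $\phi,m,f$ are non-negative functions on $[0,T]$, with $\phi$ bounded, $\nr m_{L^4}\leq B$ and $\phi\leq f+k*(m\phi)$, then $\nr\phi_{L^p}\leq C(B,p)\nr f_{L^p}$.
\end{lemma}

\begin{proof}
We split $[0,T]$ into at most $1+(2C_pB)^4$ consecutive intervals $I_j$ such that $C_p\nr m_{L^4(I_j)}\leq\frac12$. By \eqref{HLS},
\[
\nr\phi_{L^p(I_j)}\leq\nr f_{L^p}+C_pB\nr\phi_{L^p(I_1\cup\dots\cup I_{j-1})}+\tfrac12\nr\phi_{L^p(I_j)},
\]
and we conclude by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-hom}]
We fix $M$. We write $o(1)$ for a quantity which goes to 0 with $\delta$, uniformly with respect to the admissible initial data. Norms of functions of $t$ alone are taken on $\R_+$.

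\stepp We begin with the homogenized solution. Let $m(t)=\nr{v(t)}_4$. By \eqref{v-L4} we have $\nr m_{L^4}\lesssim M$, and by the Duhamel formula
\[
m\lesssim\min\big(\delta,Mt^{-\frac14}\big)+k*m^2 .
\]
The first term is $o(1)$ in $L^{12}$. Lemma \ref{lem-gron} gives $\nr m_{L^{12}}=o(1)$, and by interpolation
\begin{equation}\label{m8}
\nr{m^2}_{L^4}=\nr m_{L^8}^2=o(1).
\end{equation}
Let $\chi\in C_0^\infty(\R^2)$ be real, even, supported in $\{\abs\xi\leq\frac18\}$ and equal to 1 near 0. We set $v^\flat=\chi(D)v$ and $m^\sharp(t)=\Vert v(t)-v^\flat(t)\Vert_4$. Then
\[
m^\sharp\lesssim\min\big(\delta,Mt^{-\frac14}e^{-ct}\big)+(e^{-ct}k)*m^2 .
\]
By dominated convergence, the Young inequality and \eqref{m8}, we obtain $\Vert m^\sharp\Vert_{L^4}=o(1)$.

\stepp Now we compare the two solutions. We have $u-Wv=I_1-I_2-I_3$, where
\begin{align*}
I_1(t)&=e^{t\Lc}\uin-We^{-t\mu(D)}\uin,\\
I_2(t)&=\int_0^te^{(t-s)\Lc}\PP\divg(u\otimes u-Wv\otimes Wv)\,ds,\\
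I_3(t)&=\int_0^t\Big(e^{(t-s)\Lc}\PP\divg(Wv\otimes Wv)-We^{-(t-s)\mu(D)}\PP\divg Q(v)\Big)\,ds .
\end{align*}
By \eqref{short} and \eqref{comp1} we have $\nr{I_1(t)}_4\lesssim\min(\delta e^{Ct},Mt^{-\frac34})$, which is $o(1)$ in $L^4(\R_+)$. In $I_3$ we replace $v$ by $v^\flat$. We estimate the error by \eqref{L4} and its analog for $e^{-t\mu(D)}$, and the main part by \eqref{comp2}. This gives
\[
\nr{I_3}_4\lesssim k*(m\,m^\sharp)+\big(\jap t^{-\frac12}k\big)*m^2 .
\]
The first term is $o(1)$ in $L^4(\R_+)$ by \eqref{HLS}. So is the second by \eqref{m8}, since $\jap t^{-\frac12}k$ is integrable. Estimating $I_2$ by \eqref{L4}, we see that $\phi(t)=\nr{u(t)-Wv(t)}_4$ satisfies
\[
\phi\leq f+C\,k*\big((m+\phi)\phi\big),\qquad\nr f_{L^4}=o(1).
\]
If $\nr\phi_{L^4(0,T)}\leq1$, then Lemma \ref{lem-gron} gives $\nr\phi_{L^4(0,T)}=o(1)$, uniformly in $T$. By continuity with respect to $T$, we obtain $\nr\phi_{L^4}=o(1)$. This is the first estimate of the theorem.

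\stepp Let $n(t)=\nr{u(t)}_4$. We now know that $\nr n_{L^4}\lesssim\nr\uin_2+o(1)$. By \eqref{short} and \eqref{L4},
\[
n\lesssim\min\big(\delta e^{Ct},Mt^{-\frac14}\big)+k*n^2 .
\]
The first term is $o(1)$ in $L^{12}$ and in $L^\infty$. As above we deduce that $\nr n_{L^{12}}+\nr n_{L^6}=o(1)$. Since $k\in L^{6/5}(0,1)$ and $k\in L^{3/2}(1,+\infty)$, we get
\[
\sup_{t\geq0}n(t)\lesssim o(1)+\nr n_{L^{12}}^2+\nr n_{L^6}^2=o(1).
\]

\stepp For $t\geq t_0\geq0$, the last statement of Proposition \ref{prop-comp} gives
\[
\nr{u(t)}_2\leq\nr{e^{(t-t_0)\Lc}u(t_0)}_2+C\nr n_{L^4(t_0,+\infty)}^2 .
\]
With $t_0=0$ we obtain the uniform bound on the energy. Letting first $t$ and then $t_0$ go to $+\infty$, we obtain that $\nr{u(t)}_2\to0$.
\end{proof}

\end{document}
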